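\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumitem,mathtools,microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremi}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\act}{\curvearrowright}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\interior}{int}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Automatic small boundaries in product actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

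\begin{abstract}
We show that the product $G\times H\act X\times Y$ of two minimal actions of countable groups on infinite compact metrizable spaces always has the small boundary property. More generally, a product of two actions without finite orbits can fail this property only if, for a common prime $p$, each factor contains uncountably many minimal sets of virtually pro-$p$ type. Failure does occur, already for $G=H=\Zb$, and we determine all pairs of groups for which it occurs. In particular, two countably infinite groups have free actions whose product fails the small boundary property if and only if there is a prime $p$ for which both are virtually residually $p$. We also prove that every product of two free minimal actions of countably infinite amenable groups is almost finite.
\end{abstract}

\maketitle

\section{Introduction}

The small boundary property (SBP) is the form of zero-dimensionality that is visible to the invariant measures of a dynamical system. An action has it when the open sets whose boundaries have measure zero for all invariant Borel probability measures form a basis. Here and below, unless stated otherwise, an action is a continuous action of a countable group on a nonempty compact metrizable space. For free actions of infinite amenable groups, the SBP and dynamical comparison together are equivalent to almost finiteness \cite{KerSza20}, which in the minimal case makes the crossed product $\sZ$-stable \cite{Ker20}. The SBP is thus one of the main dynamical hypotheses in the classification of crossed products.

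We are concerned with the product $G\times H\act X\times Y$, $(g,h)(x,y)=(gx,hy)$, of two actions $G\act X$ and $H\act Y$. Kerr and Li \cite{KerLi24} proved that if $G\act X$ has the SBP and no finite orbits then its product with every action has the SBP, and that the converse holds as well. This extended results for free actions of Kopsacheilis, Liao, Tikuisis, and Vaccaro \cite{KopLiaTikVac24} and of Elliott and Niu \cite{EllNiu24}. In all of these results the product inherits the SBP from a factor.

There is reason to expect that products should also create the SBP when neither factor has it. As pointed out in \cite{KerLi24}, a product of actions of infinite amenable groups has zero mean dimension, and this yields the SBP for $\Zb^d$-actions with the marker property \cite{GutLinTsu16} and for actions with the uniform Rokhlin property \cite{Niu21}. Naryshkin derived the uniform Rokhlin property from the marker property for abelian and FC groups \cite{Nar24}. To our knowledge it is still open whether all free minimal actions of amenable groups have the uniform Rokhlin property (see \cite{Nar24,Vac26}), and for nonamenable groups this route is not available. Moreover, freeness and zero mean dimension do not suffice for the SBP, as is shown by an isometric $\Zb$-action of Dranishnikov and Levin \cite{DraLev25} (see \cite{Mey26}).

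We prove that products do create the SBP, for arbitrary groups and without freeness, unless the two factors share a specific arithmetic feature. Let $p$ be a prime. Call a minimal set $M$ of $G\act X$ {\it $p$-adic} if $G\act M$ is an inverse limit of transitive actions on finite sets $M_k$ and some finite-index subgroup of $G$ acts on every $M_k$ through a $p$-group. Call $p$ {\it persistent} for $G\act X$ if there is a sequence $(n_j)$ in $\Nb$ with the following property: for every sequence of continuous functions $f_j\colon X\to\Rb$ there is a $p$-adic minimal set $M$ such that $|f_j(M)|\le n_j$ for all $j$.

In the absence of finite orbits, persistence of $p$ requires uncountably many $p$-adic minimal sets. So a minimal action on an infinite space has no persistent primes. Neither does an action with the marker property, or one with the SBP and no finite orbits (Proposition~\ref{P-examples}).

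\begin{theoremi}\label{T-main}
Let $G\act X$ and $H\act Y$ be actions such that $G\act X$ has no finite orbits and no prime is persistent for both. Then the following are equivalent:
\begin{enumerate}
\item $G\times H\act X\times Y$ has the SBP,
\item $G\act X$ has the SBP or $H\act Y$ has no finite orbits.
\end{enumerate}
In particular, if $X$ is infinite and $G\act X$ is minimal, then its product with every action without finite orbits has the SBP.
\end{theoremi}

What is new here is that the absence of finite orbits in $Y$ implies (1); the other implications come from \cite{KerLi24}. One would naturally like to remove the hypothesis on primes, so that every product of two actions without finite orbits would have the SBP. That statement is false, and we can say exactly for which groups. Recall that a group is {\it virtually residually $p$} if it has a finite-index subgroup whose homomorphisms to finite $p$-groups separate points.

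\begin{theoremi}\label{T-groups}
Let $G$ and $H$ be countably infinite groups.
\begin{enumerate}
\item There are actions of $G$ and $H$ without finite orbits whose product fails the SBP if and only if there is a prime $p$ such that each of $G$ and $H$ has a finite-index subgroup with arbitrarily large finite $p$-group quotients.
\item There are free actions of $G$ and $H$ whose product fails the SBP if and only if there is a prime $p$ such that $G$ and $H$ are both virtually residually $p$.
\end{enumerate}
\end{theoremi}

Thus there are free counterexamples when $G=H=\Zb$ and when $G=H=\bigoplus_\Nb\Zb/2\Zb$. There are no counterexamples when $G=\bigoplus_\Nb\Zb/2\Zb$ and $H=\bigoplus_\Nb\Zb/3\Zb$, or when $G=\mathbb Q$ and $H$ is arbitrary.

The proof of Theorem~\ref{T-main} looks for functions on $X\times Y$ that rarely agree with any function of the form $a(x)+b(y)$. In Section~\ref{S-criterion} we show that it is enough to find these locally. Section~\ref{S-large} constructs them, by general position, wherever a single real function on one factor has large period. On the rest of the space the action is an inverse limit of actions with bounded orbits. This part is treated in Section~\ref{S-bounded} using Oliver's method for building actions of finite groups on contractible complexes \cite{Oli75}, and it is there that the primes appear. The counterexamples in Section~\ref{S-examples} are infinite products of highly connected free complexes, following the design of \cite{DraLev25}. Where that paper uses the Sullivan conjecture we use the Segal conjecture, as Bartsch did for Borsuk--Ulam theorems for $p$-groups \cite{Bar92}. We do not obtain a criterion for an individual pair of actions that share a persistent prime (see Question~\ref{Q-converse}).

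We end with an application to crossed products. When both actions are minimal there is a short separate argument, given in Section~\ref{S-thin}, which produces boundaries that are small in the stronger sense of dynamical subequivalence. Together with the recent comparison theorem of Glasner and Liu for zero-dimensional actions \cite{GlaLiu26}, which is not used elsewhere in the paper, it gives the following.

\begin{theoremi}\label{T-af}
Let $G\act X$ and $H\act Y$ be minimal actions of amenable groups on infinite spaces. Then $G\times H\act X\times Y$ has the SBP and comparison. If both actions are free, then the product is almost finite and $(C(X)\rtimes G)\otimes(C(Y)\rtimes H)$ is $\sZ$-stable.
\end{theoremi}

Almost finiteness of the product was obtained in \cite{KopLiaTikVac24} when one factor is almost finite. The $\sZ$-stability follows from a theorem of Fu \cite{Fu26} when one of the two crossed products has stable rank one. Theorem~\ref{T-af} needs no regularity assumption on either factor.

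\section{A local criterion for the SBP}\label{S-criterion}

Throughout, $G\act X$ and $H\act Y$ are actions, $\sM_G(X)$ is the compact set of invariant Borel probability measures on $X$, and functions are real-valued. Besides the theorem quoted above, we use three facts from \cite{KerLi24}.
\begin{enumerate}[label=(KL\arabic*),leftmargin=*]
\item Every ergodic measure in $\sM_{G\times H}(X\times Y)$ is a product $\mu\times\nu$ with $\mu\in\sM_G(X)$ and $\nu\in\sM_H(Y)$ \cite[Lemma~3.1]{KerLi24}.
\item If the product action has the SBP, then $G\act X$ has the SBP or $H\act Y$ has no finite orbits \cite[Lemma~3.2]{KerLi24}.
\item An action with the SBP and no finite orbits admits a continuous function all of whose level sets are null for all invariant measures \cite[Proposition~2.6]{KerLi24}.
\end{enumerate}
For a Borel set $S\subseteq X\times Y$ put
\[
\cp(S)=\sup\{(\mu\times\nu)(S):\mu\in\sM_G(X),\ \nu\in\sM_H(Y)\},
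\]
with $\sup\emptyset=0$. By (KL1) and ergodic decomposition, $\cp(S)=0$ implies that $S$ is null for every measure in $\sM_{G\times H}(X\times Y)$.

\begin{lemma}\label{L-Dini}
Let $\sN$ be a compact set of Borel probability measures on a compact metrizable space, and let $C_1\supseteq C_2\supseteq\cdots$ be closed sets with $\mu(\bigcap_kC_k)<c$ for all $\mu\in\sN$. Then there is a $k$ such that $\mu(C_k)<c$ for all $\mu\in\sN$.
\end{lemma}

\begin{proof}
The compact sets $\{\mu\in\sN:\mu(C_k)\ge c\}$ decrease and have empty intersection.
\end{proof}

By a {\it pair} $(A,\Omega)$ in a compact metrizable space we mean a closed set $A$ and an open set $\Omega\supseteq A$. An open set $O$ {\it interpolates} the pair if $A\subseteq O\subseteq\overline O\subseteq\Omega$. The following standard iteration will be used twice.

\begin{lemma}\label{L-iterate}
Let $\sC_1,\sC_2,\dots$ be collections of closed subsets of a compact metrizable space. Suppose that for each $n$,
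\begin{enumerate}
\item every member of $\sC_n$ has a neighbourhood all of whose compact subsets lie in $\sC_n$,
\item every pair is interpolated by an open set with boundary in $\sC_n$.
\end{enumerate}
Then every pair is interpolated by an open set with boundary in $\bigcap_n\sC_n$.
\end{lemma}

\begin{proof}
Start with a pair $(A_0,\Omega_0)$. Given $(A_{n-1},\Omega_{n-1})$, interpolate it by $O_n$ with $\partial O_n\in\sC_n$. Choose an open neighbourhood $N_n$ of $\partial O_n$ as in (1) with $\overline{N_n}\subseteq\Omega_{n-1}\setminus A_{n-1}$, and set $A_n=\overline{O_n}\setminus N_n$ and $\Omega_n=O_n\cup N_n$. Then $(A_n,\Omega_n)$ is a pair with $A_{n-1}\subseteq\interior A_n$, $\overline{\Omega_n}\subseteq\Omega_{n-1}$, and $\Omega_n\setminus A_n=N_n$. Hence $O=\bigcup_nA_n$ is open, interpolates $(A_0,\Omega_0)$, and satisfies $\partial O\subseteq N_n$ for every $n$.
\end{proof}

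\begin{definition}
Let $\eta>0$. An open rectangle $U\times V\subseteq X\times Y$ is {\it $\eta$-good} if there is an $E\in C(X\times Y)$ such that for all $a\in C(X)$ and $b\in C(Y)$,
\[
\cp\{(x,y)\in U\times V:E(x,y)=a(x)+b(y)\}\le\eta .
\]
\end{definition}

\begin{proposition}\label{P-criterion}
Suppose that for every $\eta>0$ there is a finite cover of $X\times Y$ by open rectangles $R_j$ such that $R_j$ is $\eta_j$-good and $\sum_j\eta_j\le\eta$. Then the product action has the SBP.
\end{proposition}

\begin{proof}
Fix such a cover, with witnesses $E_j$. After rescaling we may assume that $\|E_j\|<1/2$. Let $(A_1,\Omega_1)$ and $(A_2,\Omega_2)$ be pairs in $X$ and $Y$. Take a continuous $a\colon X\to[0,1]$ equal to $0$ on $A_1$ and $1$ off $\Omega_1$, and similarly $b\colon Y\to[0,1]$. For each $j$ the set
\[
O_j=\{(x,y):a(x)+b(y)-\tfrac12<E_j(x,y)\}
\]
interpolates $(A_1\times A_2,\Omega_1\times\Omega_2)$ and satisfies $\cp(\partial O_j\cap R_j)\le\eta_j$.

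By compactness there are closed rectangles $C_j\subseteq R_j$ which still cover $X\times Y$. The same construction, applied to $(C_j,R_j)$ and $E_j$, gives an open set $W_j$ interpolating $(C_j,R_j)$ with $\cp(\partial W_j)\le\eta_j$. Now $O=\bigcup_j(O_j\cap W_j)$ interpolates $(A_1\times A_2,\Omega_1\times\Omega_2)$, and
\[
\partial O\subseteq\bigcup_j\big(\partial W_j\cup(\partial O_j\cap R_j)\big),
\]
so that $\cp(\partial O)\le2\eta$.

Since $\eta$ was arbitrary, taking finite unions shows that every pair in $X\times Y$ is interpolated by open sets $O$ with $\cp(\partial O)$ arbitrarily small. Apply Lemma~\ref{L-iterate} with $\sC_n$ the collection of closed sets $C$ such that $\cp(C)<1/n$. Its first hypothesis holds by Lemma~\ref{L-Dini}.
\end{proof}

\section{Points of large period}\label{S-large}

For $f\in C(X)$ define $\pi_f\colon X\to\Rb^G$ by $\pi_f(x)=(f(gx))_{g\in G}$. This map is equivariant for the shift $(h\omega)(g)=\omega(gh)$, a convention we use for all groups. Write $\per(f,x)\in\Nb\cup\{\infty\}$ for the cardinality of the orbit of $\pi_f(x)$. For each $n$ the set $\{x:\per(f,x)>n\}$ is open and invariant, and $|f(Gx)|\le\per(f,x)$.

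The point of the next lemma is that the dimension of the target depends on neither $f$ nor $n$. Cutting different coordinates at disjoint sets of thresholds is also the device behind Meyerovitch's brickwall covers \cite{Mey26}; compare the covers with small boundaries in \cite{Nar24}.

\begin{lemma}\label{L-compress}
Let $r,n\in\Nb$, let $K\subseteq X$ be closed, and let $f\in C(X)$ satisfy $\per(f,x)>n$ for all $x\in K$. Then there are a continuous map $\varphi\colon X\to\Rb^{2r+1}$ and a Borel set $X_0\subseteq X$ such that, for all $\mu\in\sM_G(X)$ and $u\in\Rb^{2r+1}$,
\[
\mu(X\setminus X_0)\le\frac1r\qquad\text{and}\qquad\mu\big(K\cap X_0\cap\varphi^{-1}(u)\big)<\frac1n .
\]
\end{lemma}

\begin{proof}
For $x\in K$ the fibre of $\pi_f$ through $x$ has $n+1$ pairwise disjoint translates, so its measure is less than $1/n$ for every $\mu\in\sM_G(X)$. Applying Lemma~\ref{L-Dini} to the measures $\delta_x\times\mu$ on $X^2$, we find a finite set $F\subseteq G$ and a $\gamma>0$ such that
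\begin{equation}\label{E-cell}
\mu\{x'\in X:|f(gx')-f(gx)|\le\gamma\text{ for all }g\in F\}<\frac1n
\end{equation}
for all $x\in K$ and $\mu\in\sM_G(X)$.

Choose pairwise disjoint nondegenerate closed intervals $I_g\subseteq(0,\gamma)$ for $g\in F$, and put
\[
T_g=I_g+\gamma\Zb,\qquad\theta_g(t)=\frac1{|I_g|}\int_0^t1_{T_g}(s)\,ds .
\]
The function $\theta_g$ is continuous, nondecreasing, integer-valued off $T_g$, and satisfies $\theta_g(t+\gamma)=\theta_g(t)+1$. Define $\Theta\colon X\to\Rb^F$ by $\Theta(x)=(\theta_g(f(gx)))_{g\in F}$. By \eqref{E-cell}, each fibre of $\Theta$ that meets $K$ has measure less than $1/n$ for every $\mu\in\sM_G(X)$.

Let $N(x)$ be the number of $g\in F$ with $f(gx)\in T_g$, and set $X_0=\{x:N(x)\le r\}$. Since the sets $T_g$ are pairwise disjoint, every $\mu\in\sM_G(X)$ satisfies
\[
\int N\,d\mu=\sum_{g\in F}\mu(f^{-1}(T_g))\le1,
\]
and so $\mu(X\setminus X_0)\le1/r$.

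The set $\Theta(X_0)$ is bounded and its points have at most $r$ noninteger coordinates, so it lies in finitely many affine subspaces of dimension at most $r$. Differences of its points therefore lie in finitely many linear subspaces of dimension at most $2r+1$. A generic linear map $L\colon\Rb^F\to\Rb^{2r+1}$ is injective on each of the latter, and hence on $\Theta(X_0)$. Take $\varphi=L\circ\Theta$.
\end{proof}

Next we need a variant of the fact that a generic hypersurface contains no large grid (see \cite{BlaBukKar13}). Call a real matrix {\it additive} if it has the form $(a_i+b_j)_{i,j}$.

\begin{lemma}\label{L-polynomial}
Let $d,m\in\Nb$ and set $t=d+2$ and $s=(m+1)t$. There is a polynomial $P$ on $\Rb^d\times\Rb^m$ such that $(P(u_i,v_j))_{i,j}$ is not additive whenever $u_1,\dots,u_s\in\Rb^d$ are distinct and $v_1,\dots,v_t\in\Rb^m$ are distinct.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the space of polynomials of degree at most $st$. The configurations $(u_1,\dots,u_s,v_1,\dots,v_t)$ in question form a manifold of dimension $ds+mt$, and at each of them the evaluation map $\mathcal P\to\Rb^{s\times t}$ is onto. The additive matrices form a subspace of codimension $(s-1)(t-1)=ds+mt+1$. Thus the set of all (configuration, polynomial) for which the matrix is additive is a manifold of dimension $\dim\mathcal P-1$. By Sard's theorem its projection to $\mathcal P$ is not onto.
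\end{proof}

\begin{proposition}\label{P-large}
Suppose that $H\act Y$ has no finite orbits, and let $\eta>0$. Then there is an $n\in\Nb$ with the following property: if $U\subseteq X$ is open and some $f\in C(X)$ satisfies $\per(f,x)>n$ for all $x\in\overline U$, then $U\times Y$ is $\eta$-good.
\end{proposition}

\begin{proof}
Take an integer $r\ge2/\eta$, set $d=2r+1$ and $t=d+2$, and choose $\delta>0$ with $t^2\delta\le\frac12(\eta/2)^t$. The measures in $\sM_H(Y)$ are atomless. Embed $Y$ in $\Rb^\Nb$ and apply Lemma~\ref{L-Dini} to the measures $\delta_y\times\nu$ on $Y^2$. This gives an $m$ and a continuous map $\psi\colon Y\to\Rb^m$ whose fibres have measure less than $\delta$ for all $\nu\in\sM_H(Y)$. Let $s$ and $P$ be as in Lemma~\ref{L-polynomial}, and choose $n$ with $s/n\le\frac12(\eta/2)^t$.

Given $U$ and $f$, obtain $\varphi$ and $X_0$ from Lemma~\ref{L-compress} with $K=\overline U$, and put $E(x,y)=P(\varphi(x),\psi(y))$. Let $a\in C(X)$, $b\in C(Y)$, $\mu\in\sM_G(X)$, and $\nu\in\sM_H(Y)$, and set
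\[
S=\{(x,y)\in(U\cap X_0)\times Y:E(x,y)=a(x)+b(y)\}.
\]
We estimate its measure by the double counting of K\H{o}v\'ari, S\'os, and Tur\'an \cite{KovSosTur54}. For $\mathbf y\in Y^t$ let $S(\mathbf y)$ be the set of $x$ such that $(x,y_j)\in S$ for all $j$. If $\psi(y_1),\dots,\psi(y_t)$ are distinct, then $\varphi$ takes fewer than $s$ values on $S(\mathbf y)$ by the choice of $P$, and so $\mu(S(\mathbf y))\le s/n$. The remaining $\mathbf y$ form a set of $\nu^t$-measure at most $t^2\delta$. By Jensen's inequality and Fubini's theorem,
\begin{align*}
(\mu\times\nu)(S)^t&\le\int_X\nu\{y:(x,y)\in S\}^t\,d\mu(x)\\
&=\int_{Y^t}\mu(S(\mathbf y))\,d\nu^t(\mathbf y)\le t^2\delta+\frac sn\le\Big(\frac\eta2\Big)^t .
\end{align*}
Since $\mu(X\setminus X_0)\le\eta/2$, the function $E$ shows that $U\times Y$ is $\eta$-good.
\end{proof}

Propositions~\ref{P-criterion} and \ref{P-large} already prove the last sentence of Theorem~\ref{T-main}. Indeed, if $X$ is infinite and minimal and $f$ takes more than $n$ values, then $\per(f,x)>n$ for every $x$, so we can take $U=X$.

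\section{Bounded periods and the proof of Theorem~\ref{T-main}}\label{S-bounded}

For a finite group $K$ and a prime $p$, let $O^p(K)$ be the normal subgroup generated by the elements of order prime to $p$. Thus $K$ acts on the orbit of a point through a $p$-group (possibly trivial) exactly when $O^p(K)$ fixes that point. We write $Z^K$ for the set of $K$-fixed points of $Z$.

The next lemma is proved by the cell-attaching method of Oliver \cite{Oli75}. We allow infinitely many cells during the construction, which avoids finiteness obstructions, and we keep track of dimensions.

\begin{lemma}\label{L-Oliver}
Let $\Gamma\act Z$ be an action of a finite group and let $N\in\Nb$. Suppose that $Z^{O^p(K)}=\emptyset$ for all primes $p$ and all subgroups $K$ of index at most $N$. Then $Z$ admits an equivariant continuous map to a finite $\Gamma$-CW complex in which every cell has stabilizer of index $i>N$ and dimension at most $3+\log_2i$.
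\end{lemma}

\begin{proof}
For $K\le\Gamma$ let $\Pi(K)$ be the set of primes $p$ with $Z^{O^p(K)}\ne\emptyset$. This depends only on the conjugacy class of $K$, and it contains every prime if $Z^K\ne\emptyset$. If $p\in\Pi(K)$ and $K$ is a normal subgroup of $p$-power index in $K'$, then $O^p(K')=O^p(K)$ and so $p\in\Pi(K')$. Put $m(K)=2+\lfloor\log_2[\Gamma:K]\rfloor$.

Starting from the empty set, we build a $\Gamma$-CW complex $D$ by going through the conjugacy classes of subgroups $K$ with $\Pi(K)\neq\emptyset$ in order of nonincreasing cardinality. At stage $K$ we attach cells of orbit type $\Gamma/K$ and dimension at most $m(K)+1$ so that $D^K$ becomes simply connected and $\Zb_{(p)}$-acyclic for all $p\in\Pi(K)$. Later stages do not change $D^K$.

Consider stage $K$. Write $m=m(K)$, $W=N_\Gamma(K)/K$, and $R=\Zb[1/q:q\text{ prime},\ q\notin\Pi(K)]$. Attaching cells of type $\Gamma/K$ to $D$ amounts to attaching free $W$-orbits of cells to $D^K$. The cells already in $D^K$ have stabilizers properly containing $K$, so they have dimension at most $m$. Attach free orbits of cells of dimension at most $m$ to turn $D^K$ into an $(m-1)$-connected complex $C$. Then $M=H_m(C;R)$ is free over $R$, being a submodule of the module of cellular $m$-chains.

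We claim that $M$ is projective over $RW$. Let $P$ be a nontrivial $p$-subgroup of $W$. If $p\notin\Pi(K)$ then $p$ is invertible on $M$, and so the Tate cohomology $\hat H^*(P;M)$ vanishes. Suppose that $p\in\Pi(K)$. For each nontrivial $Q\le P$, its preimage $K'$ in $N_\Gamma(K)$ was treated earlier and has $p\in\Pi(K')$, so $C^Q=D^{K'}$ is $\Zb_{(p)}$-acyclic. These subcomplexes form a family closed under intersection, and by Mayer--Vietoris their union $C_0$ is $\Zb_{(p)}$-acyclic. The cellular chain complex of $(C,C_0)$ over $\Zb_{(p)}$ consists of free $\Zb_{(p)}P$-modules in degrees $0,\dots,m$, and its only homology is $M\otimes\Zb_{(p)}$ in degree $m$. It therefore splits, $M\otimes\Zb_{(p)}$ is projective over $\Zb_{(p)}P$, and again $\hat H^*(P;M)=0$.

Thus $M$ is cohomologically trivial. By Rim's theorem such a module has projective dimension at most one over $\Zb W$ \cite[Section~VI.8]{Bro82}. Tensoring with $R$ gives an exact sequence $0\to M_1\to M_0\to M\to0$ with $M_0$ and $M_1$ projective over $RW$. It splits over $R$. Since $W$ is finite, $M_1$ is a summand of a coinduced module, and so the sequence splits over $RW$. This proves the claim.

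Now attach sufficiently many free orbits of $m$-cells, each cell along a constant map. This adds to $M$ a free module of large infinite rank, and so makes it free over $RW$ by the Eilenberg swindle. After multiplication by units of $R$, the elements of a basis lie in $H_m(C;\Zb)\cong\pi_m(C)$. Attaching free orbits of $(m+1)$-cells along them gives a simply connected $R$-acyclic complex, which completes stage $K$.

All cells of the resulting complex $D$ satisfy the stated bounds, and $D^K$ is contractible whenever $Z^K\ne\emptyset$. Take a continuous $\psi\colon Z\to\Rb^d$ with fibres of such small diameter that the equivariant map $z\mapsto(\psi(\gamma z))_{\gamma\in\Gamma}$ avoids the $K$-fixed subspace of $(\Rb^d)^\Gamma$ for every $K$ with $Z^K=\emptyset$. The complement of these subspaces is a smooth $\Gamma$-manifold, hence a $\Gamma$-CW complex, and $D^K$ is contractible for each of its stabilizers $K$. We can therefore map it equivariantly into $D$ one orbit of cells at a time. The image of $Z$ lies in a finite invariant subcomplex.
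\end{proof}

\begin{lemma}\label{L-target}
Let $0<\eta<1$ and let $\Gamma=\Gamma_1\times\Gamma_2$ be a product of finite groups. Let $T\subseteq\Rb^\Gamma$ be the set of $\Gamma_1\times\Gamma_2$ matrices that agree with each additive matrix in fewer than $\eta|\Gamma|$ entries. Then $T$ is open and $\Gamma$-invariant. Suppose that $K\le L_1\times L_2$, where $L_j\le\Gamma_j$ and $[\Gamma_j:L_j]\ge4\eta^{-4}$ for $j=1,2$. Then $T^K$ is the complement in $(\Rb^\Gamma)^K$ of finitely many linear subspaces of codimension at least $\eta^4[\Gamma:K]/8$.
\end{lemma}

\begin{proof}
For $S\subseteq\Gamma$ let $V_S$ be the linear space of matrices that agree on $S$ with an additive matrix. Then $T$ is the complement of the union of the $V_S$ with $|S|\ge\eta|\Gamma|$, so it is open. It is invariant because $\Gamma$ acts by permuting rows and columns.

Fix such an $S$. By two applications of the Cauchy--Schwarz inequality, a proportion at least $\eta^4$ of the quadruples $(g,g',h,h')\in\Gamma_1^2\times\Gamma_2^2$ satisfy $\{g,g'\}\times\{h,h'\}\subseteq S$. Discard those with $gL_1=g'L_1$ or $hL_2=h'L_2$. A proportion at least $\eta^4/2$ of all quadruples remains. Each remaining quadruple gives an equation
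\[
\omega(g,h)-\omega(g',h)-\omega(g,h')+\omega(g',h')=0
\]
valid on $V_S$, which involves four distinct coordinates of $(\Rb^\Gamma)^K=\Rb^{\Gamma/K}$. As $(g,h)K$ is uniformly distributed when the quadruple is, at least $\eta^4[\Gamma:K]/2$ coordinates occur in these equations. Select equations successively, each involving a coordinate absent from the earlier ones, for as long as possible. This yields at least $\eta^4[\Gamma:K]/8$ linearly independent equations.
\end{proof}

\begin{proposition}\label{P-bounded}
Let $X'\subseteq X$ and $Y'\subseteq Y$ be nonempty closed invariant sets without finite orbits. Suppose that there are point-separating sequences $(f_j)$ in $C(X)$ and $(f_j')$ in $C(Y)$ such that, for each $j$, $\per(f_j,\cdot)$ is bounded on $X'$ and $\per(f'_j,\cdot)$ is bounded on $Y'$. Suppose also that there is no prime $p$ for which both $X'$ and $Y'$ contain a $p$-adic minimal set. Then for every $0<\eta<1$ the set $X'\times Y'$ is contained in an $\eta$-good open rectangle.
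\end{proposition}

\begin{proof}
Let $X_k$ be the image of $X'$ under $(\pi_{f_1},\dots,\pi_{f_k})$, and define $Y_k$ likewise. Each $X_k$ and $Y_k$ has orbits of bounded size, and $X'\times Y'$ is the inverse limit of the spaces $Z_k=X_k\times Y_k$. Write $G$ and $H$ as increasing unions of finitely generated subgroups $G_k$ and $H_k$, and set $\Lambda_k=G_k\times H_k$. A finitely generated group has finitely many subgroups of each finite index, so $\Lambda_k$ acts on $Z_k$ through a finite group.

\smallskip
\noindent{\it Step 1. Given $N$, for all large $k$ no subgroup of index at most $N$ in $\Lambda_k$ acts on one of its orbits in $Z_k$ through a group of prime power order.}

Suppose otherwise. For infinitely many $k$ we then have a subgroup $A_k\le\Lambda_k$ of index at most $N$, a prime $p_k$, and a point $z_k\in X'\times Y'$ such that $A_k$ acts through a $p_k$-group on the orbit of the image of $z_k$ in $Z_k$. Pass to a subsequence along which $z_k$ converges to some $z=(x,y)$, the primes $p_k$ are constant or tend to infinity, and for each $l$ the group $A_k\cap\Lambda_l$ is eventually equal to some $A^{(l)}$. Then $A=\bigcup_lA^{(l)}$ has index at most $N$ in $G\times H$. Let $p$ be the common value of the $p_k$ if they are constant, and let $p=2$ otherwise.

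Let $Q_l$ be the finite image of $A^{(l)}$ in the homeomorphism group of $Z_l$. For large $k$ the group $O^{p_k}(Q_l)$ fixes the image of $z_k$ in $Z_l$. It also contains $O^p(Q_l)$, since it is eventually all of $Q_l$ when $p_k\to\infty$. So $O^p(Q_l)$ fixes the image of $z$ in $Z_l$. It follows that $A^{(l)}$ acts through a $p$-group on the orbit of the image of $z$ in $Z_i$ whenever $l\ge i$. The $A$-orbit of this image is finite, so on letting $l\to\infty$ we get the same conclusion for $A$.

Consequently the normal core of $A\cap G$ in $G$ acts through a $p$-group on the $G$-orbit of the image of $x$ in each $X_i$. Thus $\overline{Gx}$ is a $p$-adic minimal set. So is $\overline{Hy}$, contrary to our hypothesis.

\smallskip
\noindent{\it Step 2. A map to the set $T$.}

Take an integer $n\ge4\eta^{-4}$. By compactness and the absence of finite orbits, there is an $l$ such that $\psi=(f_1,\dots,f_l)$ takes at least $n$ values on each $G_l$-orbit in $X'$ and $(f'_1,\dots,f'_l)$ takes at least $n$ values on each $H_l$-orbit in $Y'$. Let $c$ bound the sizes of the $G$-orbits in $X_l$ and the $H$-orbits in $Y_l$. Choose $N$ so that
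\begin{equation}\label{E-N}
3+\log_2i+2lc<\eta^4i/8\qquad\text{for all }i>N,
\end{equation}
and then choose $k\ge l$ as in Step~1. Let $\Gamma_1$ and $\Gamma_2$ be the finite images of $G_k$ and $H_k$ in the homeomorphism groups of $X_k$ and $Y_k$, and put $\Gamma=\Gamma_1\times\Gamma_2$. Lemma~\ref{L-Oliver} gives a finite $\Gamma$-CW complex $D$ and an equivariant map $Z_k\to D$.

The equivariant map $X_k\to(\Rb^l)^{\Gamma_1}$, $x\mapsto(\psi(gx))_{g\in\Gamma_1}$, takes its values among the vectors whose orbit has between $n$ and $c$ elements. These vectors form a relatively open invariant subset of a finite union of linear subspaces of dimension at most $lc$. The image is therefore contained in a compact invariant polyhedron $C_1$ of dimension at most $lc$ whose orbits all have at least $n$ elements. We triangulate $C_1$ equivariantly. In the same way we obtain a $\Gamma_2$-map $Y_k\to C_2$.

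Consider a cell of the $\Gamma$-CW complex $D\times C_1\times C_2$, with stabilizer $K$ of index $i$. Then $i>N$, the cell has dimension at most $3+\log_2i+2lc$, and $K$ satisfies the hypothesis of Lemma~\ref{L-target}. By \eqref{E-N} and general position, every map from the boundary of this cell to $T^K$ extends to a map from the cell to $T^K$. Induction over the orbits of cells gives an equivariant map $D\times C_1\times C_2\to T$, and hence an equivariant map $\Phi\colon Z_k\to T$.

\smallskip
\noindent{\it Step 3. The rectangle.}

Pull back the coordinate of $\Phi$ at the identity to $X'\times Y'$ and extend it to a function $E\in C(X\times Y)$. Choose $F_1\subseteq G_k$ and $F_2\subseteq H_k$ mapping bijectively onto $\Gamma_1$ and $\Gamma_2$, and identify $F=F_1\times F_2$ with $\Gamma$. By equivariance of $\Phi$, the open set
\[
\Omega=\{z\in X\times Y:(E(\gamma z))_{\gamma\in F}\in T\}
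\]
contains $X'\times Y'$. So there is an open rectangle with $X'\times Y'\subseteq U\times V\subseteq\bigcap_{\gamma\in F}\gamma\Omega$.

Let $a\in C(X)$ and $b\in C(Y)$, and let $S$ be the set of $(x,y)\in U\times V$ with $E(x,y)=a(x)+b(y)$. If $z\notin\Omega$ then $\gamma z\notin S$ for all $\gamma\in F$. If $z=(x,y)\in\Omega$ then $\gamma z\in S$ for fewer than $\eta|F|$ elements $\gamma\in F$, because the matrix $(a(gx)+b(hy))_{g\in F_1,h\in F_2}$ is additive. Integrating over $z$ against any invariant measure gives $\cp(S)\le\eta$.
\end{proof}

\begin{proposition}\label{P-examples}
A prime $p$ is not persistent for $G\act X$ in each of the following cases:
\begin{enumerate}
\item there are no finite orbits and only countably many $p$-adic minimal sets,
\item there are no finite orbits and the action has the SBP,
\item there are no finite orbits and $X$ is a subshift of $([0,1]^d)^G$ for some $d\in\Nb$,
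\item for every $n$ there is an open set $U$ with $GU=X$ that has $n$ pairwise disjoint translates, as happens when $G$ is infinite and the action has the marker property.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(n_j)$ be given. In case (1), let $f_j$ take more than $n_j$ values on the $j$th $p$-adic minimal set. In case (2), the function in (KL3) has infinite range on each $p$-adic minimal set, because such a set carries an invariant measure. In case (3), use the $d$ coordinate functions at the identity. If they all had finite range on a $p$-adic minimal set $M=\varprojlim M_k$, then they would factor through some $M_k$ and $M$ would be finite. In case (4), compactness gives a closed set $C$ with $GC=X$ having $n_1+1$ pairwise disjoint translates, and we let $f_1$ take distinct constant values on these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-main}]
(1)$\Rightarrow$(2). This is (KL2).

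(2)$\Rightarrow$(1). If $G\act X$ has the SBP, this is \cite[Theorem~1]{KerLi24}. Assume then that neither action has finite orbits, and let $0<\eta<1$. For each $j\in\Nb$ take $n_j$ as in Proposition~\ref{P-large} for the tolerance $2^{-j}\eta$, large enough to work also with the two actions interchanged.

Partition $\Nb$ into infinite sets $J_0$ and $J_p$, where $p$ ranges over the primes. Choose functions $f_j\in C(X)$ for $j\in J_0$ that separate points. If $p$ is not persistent for $G\act X$, choose $f_j$ for $j\in J_p$ so that every $p$-adic minimal set $M$ satisfies $|f_j(M)|>n_j$ for some $j\in J_p$. Let the remaining $f_j$ be zero. The closed invariant set
\[
X'=\{x\in X:\per(f_j,x)\le n_j\text{ for all }j\}
\]
can contain a $p$-adic minimal set only if $p$ is persistent for $G\act X$. Construct $f_j'\in C(Y)$ and $Y'\subseteq Y$ in the same way. By Proposition~\ref{P-bounded} there are open sets $U\supseteq X'$ and $V\supseteq Y'$ such that $U\times V$ is $\eta$-good. (If $X'$ or $Y'$ is empty, take the corresponding open set to be empty.)

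The compact set $X\setminus U$ is covered by the open sets $\{x:\per(f_j,x)>n_j\}$. It is therefore covered by finitely many open sets $U_1,\dots,U_J$ such that $\per(f_j,\cdot)>n_j$ on $\overline{U_j}$. Each $U_j\times Y$ is $2^{-j}\eta$-good. Likewise $Y\setminus V$ is covered by finitely many open sets $V_j$ such that $X\times V_j$ is $2^{-j}\eta$-good. Together with $U\times V$ these rectangles cover $X\times Y$, and their tolerances add up to at most $3\eta$. Proposition~\ref{P-criterion} now gives (1).

The last sentence of the theorem follows from Proposition~\ref{P-examples}(1).
\end{proof}

\section{Counterexamples and the proof of Theorem~\ref{T-groups}}\label{S-examples}

We recall some facts about equivariant stable cohomotopy, for which see \cite{May96}. Let $\Gamma$ be a finite group, $Z$ a finite $\Gamma$-CW complex, and $V$ a finite-dimensional real representation with one-point compactification $S^V$, based at $\infty$. Set
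\[
\pi^V_\Gamma(Z)=\varinjlim_W\,[Z_+\wedge S^W,S^{V\oplus W}]^\Gamma,
\]
where the brackets denote based equivariant homotopy classes and $W$ runs over the multiples of the regular representation. This is a finitely generated abelian group and a module over the Burnside ring $A(\Gamma)$.

The {\it Euler class} $e(Z,V)\in\pi^V_\Gamma(Z)$ is represented by the map $Z_+\to S^V$ sending $Z$ to $0$. It is natural in $Z$. It vanishes if there is an equivariant map $\sigma\colon Z\to V\setminus\{0\}$, since $t\sigma$ for $t\in[0,\infty]$ is then a null-homotopy. For a normal subgroup $C$ of $\Gamma$, restricting maps to $C$-fixed points defines a homomorphism
\begin{equation}\label{E-fixed}
\pi^V_\Gamma(Z)\to\pi^{V^C}_{\Gamma/C}(Z^C)
\end{equation}
which sends $e(Z,V)$ to $e(Z^C,V^C)$.

We use Carlsson's solution of the Segal conjecture \cite{Car84} in the following form, due to Adams, Haeberly, Jackowski, and May \cite{AdaHaeJacMay88} (see also \cite[Chapter~XX]{May96}).

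\begin{theorem}\label{T-Segal}
Let $I$ be the augmentation ideal of $A(\Gamma)$, and let $E_1\subseteq E_2\subseteq\cdots$ be finite invariant subcomplexes exhausting a contractible free $\Gamma$-CW complex. Put $M=\pi^V_\Gamma(Z)$. Then the projections $Z\times E_r\to Z$ induce an isomorphism of pro-groups $\{M/I^mM\}_m\to\{\pi^V_\Gamma(Z\times E_r)\}_r$. In particular, for each $m$ there is an $r$ such that the kernel of $M\to\pi^V_\Gamma(Z\times E_r)$ lies in $I^mM$.
\end{theorem}

When $\Gamma$ is a $p$-group, for each $a\in\Nb$ we have $I^m\subseteq p^aA(\Gamma)$ for large $m$. Indeed, counting fixed points of subgroups embeds $A(\Gamma)$ in a finite power of $\Zb$ with cokernel annihilated by $|\Gamma|$, and for an element of $I$ all of these counts are divisible by $p$. So in this case we may replace $I^mM$ by $p^aM$ in the last sentence of Theorem~\ref{T-Segal}.

\begin{proposition}\label{P-constant}
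Let $p$ be a prime, and let $G=G_0\ge G_1\ge\cdots$ and $H=H_0\ge H_1\ge\cdots$ be normal subgroups of $p$-power index. Then there are $r_k\in\Nb$ such that, for the natural actions on the products of iterated joins
\[
X=\prod_{k\ge1}(G/G_k)^{*r_k}\qquad\text{and}\qquad Y=\prod_{k\ge1}(H/H_k)^{*r_k},
\]
every continuous function $X\times Y\to\Rb$ is constant on some orbit of $G\times H$.
\end{proposition}

\begin{proof}
Let $\Gamma_k=G/G_k\times H/H_k$, and let $V_k\subseteq\Rb^{\Gamma_k}$ be the representation consisting of the functions with sum zero. We choose the $r_k$ recursively so that, for the finite $\Gamma_k$-CW complex
\[
Z_k=\prod_{j=1}^k\big((G/G_j)^{*r_j}\times(H/H_j)^{*r_j}\big),
\]
the class $e_k=e(Z_k,V_k)$ is not annihilated by any integer prime to $p$. For $k=0$ the space is a point, $V_0=0$, and $e_0$ is the generator of $\Zb$.

Suppose that $e_{k-1}$ has this property. As it lies in a finitely generated abelian group, it is not divisible by $p^a$ for some $a$. Regard $Z_{k-1}$ as a $\Gamma_k$-complex and set $M=\pi^{V_k}_{\Gamma_k}(Z_{k-1})$ and $e=e(Z_{k-1},V_k)\in M$. The kernel $C$ of $\Gamma_k\to\Gamma_{k-1}$ acts trivially on $Z_{k-1}$, and $V_k^C\cong V_{k-1}$. Hence \eqref{E-fixed} sends $e$ to $e_{k-1}$, and so $e\notin p^aM$.

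The complexes $E_r=(G/G_k)^{*r}\times(H/H_k)^{*r}$ exhaust a contractible free $\Gamma_k$-CW complex. By Theorem~\ref{T-Segal} we can choose $r_k$ so that the kernel of $M\to\pi^{V_k}_{\Gamma_k}(Z_k)$ lies in $p^aM$. This map sends $e$ to $e_k$. If $qe_k=0$ for an integer $q$ prime to $p$, then $qe\in p^aM$ and therefore $e\in p^aM$, which is false. This completes the recursion.

Suppose now that some $f\in C(X\times Y)$ is nonconstant on every orbit. By compactness its oscillation on orbits is bounded away from zero, so all functions close to $f$ are also nonconstant on every orbit. We may thus assume that $f$ factors through some $Z_k$. Subtracting from $(f(\gamma z))_{\gamma\in\Gamma_k}$ its mean defines an equivariant map $Z_k\to V_k\setminus\{0\}$. Then $e_k=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-groups}]
Suppose that $G\act X$ and $H\act Y$ have no finite orbits and that their product fails the SBP. By Theorem~\ref{T-main} some prime $p$ is persistent for both, so each contains an infinite $p$-adic minimal set. Let $M=\varprojlim M_k$ be such a set in $X$, and let $A\le G$ be a finite-index subgroup whose image $A_k$ in the permutation group of $M_k$ is a $p$-group for all $k$. The orders $|A_k|\ge|M_k|/[G:A]$ are unbounded. If the action is free then $A$ embeds in $\prod_kA_k$. The same applies to $H$, which proves necessity in (1) and (2).

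Conversely, let $G_0\le G$ and $H_0\le H$ be finite-index subgroups with arbitrarily large finite $p$-group quotients. Taking finite intersections of kernels, we get decreasing sequences of normal subgroups $G_k$ of $G_0$ and $H_k$ of $H_0$ whose indices are powers of $p$ tending to infinity. In the situation of (2) we take $G_0$ and $H_0$ residually $p$ and arrange that both sequences have trivial intersection.

Let $G_0\act X$ and $H_0\act Y$ be given by Proposition~\ref{P-constant}. Since a finite group acts freely on its iterated joins, these actions have no finite orbits, and in the situation of (2) they are free. Every orbit closure in $X\times Y$ is an inverse limit of finite orbits and so carries an invariant measure. Thus every continuous function on $X\times Y$ has a level set of full measure for some invariant measure. By (KL3), the action $G_0\times H_0\act X\times Y$ fails the SBP.

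Finally, induce the two actions to $\tilde X=G\times_{G_0}X$ and $\tilde Y=H\times_{H_0}Y$. This preserves freeness and the absence of finite orbits. The space $X\times Y$ is a clopen subset of $\tilde X\times\tilde Y$, and each measure in $\sM_{G_0\times H_0}(X\times Y)$ is a multiple of the restriction of a measure in $\sM_{G\times H}(\tilde X\times\tilde Y)$. The SBP for $\tilde X\times\tilde Y$ would therefore pass to $X\times Y$, and so it fails.
\end{proof}

Theorem~\ref{T-groups} shows that the hypothesis on primes in Theorem~\ref{T-main} is sharp at the level of groups. We have not been able to decide the corresponding converse for a single action.

\begin{question}\label{Q-converse}
Suppose that $G\act X$ has no finite orbits and has a persistent prime. Must there be an action $H\act Y$ without finite orbits such that the product fails the SBP?
\end{question}

\section{Thin boundaries and the proof of Theorem~\ref{T-af}}\label{S-thin}

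In this section $X$ and $Y$ are infinite and both actions are minimal. Put $Z=X\times Y$ and $\Lambda=G\times H$. None of $X$, $Y$, $Z$ has isolated points, and all invariant measures are atomless.

For a closed set $C\subseteq Z$ and an open set $W\subseteq Z$, write $C\prec W$ if there are finitely many open sets $D_i$ covering $C$ and elements $s_i\in\Lambda$ such that the sets $s_iD_i$ are pairwise disjoint subsets of $W$. By shrinking and thickening, one may equivalently use closed sets $D_i$. The action has {\it comparison} if $C\prec B$ whenever $A$ and $B$ are nonempty open sets with $\mu(A)<\mu(B)$ for all $\mu\in\sM_\Lambda(Z)$ and $C\subseteq A$ is closed \cite{Ker20}. Call a closed set $C$ {\it thin} if $C\prec W$ for every nonempty open $W$ (compare \cite{GefHuaKra26}). Thin sets are null for all invariant measures. Closed subsets, translates, and finite unions of thin sets are thin, the last because each nonempty open set contains any finite number of disjoint nonempty open sets.

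The next proposition does not require amenability.

\begin{proposition}\label{P-thin}
Every pair in $Z$ is interpolated by an open set with thin boundary.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{L-iterate} with $\sC_n=\{C:C\prec W_n\}$, where $(W_n)$ is a basis of nonempty open sets. It suffices to show that every pair can, for each nonempty open $W$, be interpolated by an open set $O$ with $\partial O\prec W$. The pairs with this property are closed under finite unions and finite intersections, as one sees by passing to disjoint open subsets of $W$. By compactness and symmetry we need only treat $(X\times B,X\times V)$, where $(B,V)$ is a pair in $Y$. We may also assume that $W=W'\times W''$ is a rectangle.

Choose $h_1,\dots,h_m\in H$ with $\bigcup_jh_j^{-1}W''=Y$. Since each orbit in $X$ meets $W'$ in infinitely many points, there are a nonempty open set $U\subseteq X$ and $t_1,\dots,t_m\in G$ such that the sets $t_jU$ are pairwise disjoint subsets of $W'$. The elements $(t_j,h_j)$ move the sets $U\times h_j^{-1}W''$ to pairwise disjoint subsets of $W$. Hence $C\prec U\times Y$ implies $C\prec W$.

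Take a nonzero continuous $\phi\colon X\to[0,1]$ vanishing off $U$. By minimality there are $g_1,\dots,g_n\in G$ with $\max_i\phi(g_ix)>0$ for all $x$. Choose distinct $\lambda_1,\dots,\lambda_n\in(0,1)$ and define $f\colon X\to(0,1)$ by
\[
f(x)=\max_{1\le i\le n}\lambda_i\phi(g_ix).
\]
Let $b\colon Y\to[0,1]$ be continuous, equal to $0$ on $B$ and $1$ off $V$. As in \cite{KerLi24} we cut along a graph: the open set $O=\{(x,y):b(y)<f(x)\}$ interpolates $(X\times B,X\times V)$. Its boundary is covered by the closed sets
\[
D_i=\{(x,y):b(y)=f(x)=\lambda_i\phi(g_ix)\}.
\]
Every $(x,y)\in(g_i,e)D_i$ satisfies $\phi(x)>0$ and $b(y)/\phi(x)=\lambda_i$. The sets $(g_i,e)D_i$ are therefore pairwise disjoint subsets of $U\times Y$, and so $\partial O\prec W$.
\end{proof}

We use the following theorem of Glasner and Liu \cite{GlaLiu26}. Let a countably infinite amenable group act on a nonempty compact Hausdorff zero-dimensional space, and let $A$ and $B$ be clopen sets with $\lambda(A)<\lambda(B)$ for all invariant regular Borel probability measures $\lambda$. Then $A$ has a finite clopen partition whose members can be translated to pairwise disjoint subsets of $B$. Our passage to a zero-dimensional extension is modelled on \cite[Section~7]{KerSza20}.

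\begin{proof}[Proof of Theorem~\ref{T-af}]
The SBP follows from Proposition~\ref{P-thin}. Let $\sB$ be the $\Lambda$-invariant Boolean algebra of subsets of $Z$ with thin boundary, let $S$ be its Stone space, and write $\hat D\subseteq S$ for the clopen set corresponding to $D\in\sB$. Since $\sB$ contains a basis, the closures of the members of an ultrafilter $\xi\in S$ meet in a single point $\pi(\xi)$. We have
\[
\pi^{-1}(\interior D)\subseteq\hat D\subseteq\pi^{-1}(\overline D)\qquad(D\in\sB),
\]
and $\pi\colon S\to Z$ is continuous and equivariant. In particular $\lambda(\hat D)=(\pi_*\lambda)(D)$ for every open $D\in\sB$ and every invariant measure $\lambda$ on $S$.

Let $A$, $B$, and $C$ be as in the definition of comparison. Interpolate $(C,A)$ by an open set $A'\in\sB$. Fix $z\in B$ and write $B\setminus\{z\}$ as an increasing union of open sets $B_n\in\sB$ with $\overline{B_n}\subseteq B\setminus\{z\}$. The functions $\mu\mapsto\mu(B_n)-\mu(A')$ are continuous on $\sM_\Lambda(Z)$ and increase to a strictly positive limit. So for some $n$ the set $B'=B_n$ satisfies $\mu(A')<\mu(B')$ for all $\mu\in\sM_\Lambda(Z)$.

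The theorem of Glasner and Liu, applied in $S$, gives a finite partition of $A'$ into sets $D_i\in\sB$ and elements $s_i\in\Lambda$ such that the sets $s_iD_i$ are pairwise disjoint subsets of $B'$. The set $\bigcup_i\partial D_i$ is thin, so $\bigcup_i\partial D_i\prec B\setminus\overline{B'}$. The open sets witnessing this, together with the interiors of the $D_i$, show that $C\prec B$. Thus the product has comparison.

If both actions are free then so is the product. A free action of a countably infinite amenable group with the SBP and comparison is almost finite \cite[Theorem~6.1]{KerSza20}, and if it is also minimal then its crossed product is $\sZ$-stable \cite[Theorem~12.4]{Ker20}. Here that crossed product is $(C(X)\rtimes G)\otimes(C(Y)\rtimes H)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AdaHaeJacMay88}
J. F. Adams, J.-P. Haeberly, S. Jackowski, and J. P. May. A generalization of the Segal conjecture. {\it Topology} {\bf 27} (1988), 7--21.

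\bibitem{Bar92}
T. Bartsch. On the existence of Borsuk--Ulam theorems. {\it Topology} {\bf 31} (1992), 533--543.

\bibitem{BlaBukKar13}
P. V. M. Blagojevi\'c, B. Bukh, and R. Karasev. Tur\'an numbers for $K_{s,t}$-free graphs: topological obstructions and algebraic constructions. {\it Israel J. Math.} {\bf 197} (2013), 199--214.

\bibitem{Bro82}
K. S. Brown. {\it Cohomology of Groups}. Graduate Texts in Mathematics, 87. Springer, 1982.

\bibitem{Car84}
G. Carlsson. Equivariant stable homotopy and Segal's Burnside ring conjecture. {\it Ann. of Math. (2)} {\bf 120} (1984), 189--224.

\bibitem{DraLev25}
A. Dranishnikov and M. Levin. A free $\Zb$-action by isometries on a compact metric space which is not embeddable into a cubical shift. arXiv:2508.14628.

\bibitem{EllNiu24}
G. A. Elliott and Z. Niu. On the small boundary property and $\sZ$-absorption. Preprint, 2024.

\bibitem{Fu26}
X. Fu. Stable rank one and Jiang--Su stability of tensor products. arXiv:2612.35685.

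\bibitem{GefHuaKra26}
S. Geffen, S. Hua, and J. Kranz. Dynamical comparison for local homeomorphisms. arXiv:2608.13000.

\bibitem{GlaLiu26}
E. Glasner and C. Liu. Comparison and almost finiteness for actions of amenable groups. arXiv:2609.23702.

\bibitem{GutLinTsu16}
Y. Gutman, E. Lindenstrauss, and M. Tsukamoto. Mean dimension of $\Zb^k$-actions. {\it Geom. Funct. Anal.} {\bf 26} (2016), 778--817.

\bibitem{Ker20}
D. Kerr. Dimension, comparison, and almost finiteness. {\it J. Eur. Math. Soc.} {\bf 22} (2020), 3697--3745.

\bibitem{KerLi24}
D. Kerr and H. Li. The small boundary property in products. arXiv:2406.12697.

\bibitem{KerSza20}
D. Kerr and G. Szab\'o. Almost finiteness and the small boundary property. {\it Comm. Math. Phys.} {\bf 374} (2020), 1--31.

\bibitem{KopLiaTikVac24}
G. Kopsacheilis, H.-C. Liao, A. Tikuisis, and A. Vaccaro. Uniform property $\Gamma$ and the small boundary property. Preprint, 2024.

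\bibitem{KovSosTur54}
T. K\H{o}v\'ari, V. T. S\'os, and P. Tur\'an. On a problem of K. Zarankiewicz. {\it Colloq. Math.} {\bf 3} (1954), 50--57.

\bibitem{May96}
J. P. May. {\it Equivariant Homotopy and Cohomology Theory}. CBMS Regional Conference Series in Mathematics, 91. American Mathematical Society, 1996.

\bibitem{Mey26}
T. Meyerovitch. A new notion of dimension for dynamical systems and shift embeddability. arXiv:2601.13161.

\bibitem{Nar24}
P. Naryshkin. URP, comparison, mean dimension, and sharp shift embeddability. arXiv:2410.01757.

\bibitem{Niu21}
Z. Niu. $\sZ$-stability of transformation group C$^*$-algebras. {\it Trans. Amer. Math. Soc.} {\bf 374} (2021), 7525--7551.

\bibitem{Oli75}
R. Oliver. Fixed-point sets of group actions on finite acyclic complexes. {\it Comment. Math. Helv.} {\bf 50} (1975), 155--177.

\bibitem{Vac26}
A. Vaccaro. Stable rank one, tracial local homogeneity and uniform property $\Gamma$. arXiv:2604.24682.

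\end{thebibliography}

\end{document}
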